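\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{algorithm}{Algorithm}

\title{A Polynomial-Time Method for the Entropy Rate of Hidden Markov Processes with a Fixed Number of States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the entropy rate of a stationary hidden Markov process with $d$ hidden states can be computed to $b$ binary digits in $L^{O(1)}(b+\log d)^{O(d)}$ bit operations, where $L$ is the length of the input. For every fixed $d$ this is polynomial time, which settles the algorithmic form of a problem that goes back to Blackwell. The method is deterministic and needs no positivity, irreducibility, or stability of the filter. It alternates between merging two time steps and shrinking the alphabet. The second operation matches a function of Stieltjes type on a grid that does not depend on the process, and its error is controlled by Zolotar\"ev's minimal deviation problem.

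We also prove that the exponent $O(d)$ cannot be replaced by $o(d)$ unless the exponential time hypothesis fails. A variant of the method computes the Lyapunov exponent of random products of positive matrices of fixed size in polynomial time.
\end{abstract}
\textit{Keywords}: hidden Markov process, entropy rate, Lyapunov exponent, rational approximation, Zolotar\"ev problem

\section{Introduction}
Hidden Markov processes are a standard model for sources and channels with memory, and they arise in the same form in statistical mechanics and symbolic dynamics. Their entropy rate determines optimal compression rates and the information rates of finite-state channels. Blackwell \cite{Blackwell} expressed it in 1957 as an integral against an invariant measure of the filter. This measure is rarely explicit, and the evaluation of the entropy rate has been studied ever since; see the collection \cite{MPW}.

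A stationary hidden Markov process with $d\ge2$ states is specified by
\begin{itemize}
\item a finite family $\cM=(M_y)_{y\in\cY}$ of nonnegative $d\times d$ matrices whose sum $P$ is row-stochastic, where $(M_y)_{ij}$ is the probability of moving from state $i$ to state $j$ while emitting the letter $y$,
\item a probability vector $\pi$ with $\pi^TP=\pi^T$.
\end{itemize}
This covers functions of Markov chains and Markov chains observed through memoryless channels. With $\varphi_E(t):=t\ln t$ and $\one:=(1,\dots,1)^T$, the block entropies and the entropy rate are
\begin{align}
\label{eq:entropy}
H_n(\cM):=-\sum_{y_1,\dots,y_n}\varphi_E\big(\pi^TM_{y_1}\cdots M_{y_n}\one\big),\qquad h:=\lim_{n\to\infty}\frac{H_n(\cM)}{n}.
\end{align}
Given rational data of total bit length $L$, can $h$ be approximated within $2^{-b}$ in time polynomial in $L$ and $b$? We are not aware of such an algorithm even for a binary symmetric chain observed through a binary symmetric channel.

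One class of methods relies on the filter forgetting its past. It contains Birch's bounds \cite{Birch}, quantization of the filter \cite{OW}, and simulation \cite{ALVKZ,JC}. Their cost is exponential in $b$. Moreover, forgetting can fail for an irreducible and aperiodic hidden chain \cite{Kaijser}. A second line of work gives analyticity under positivity assumptions \cite{HM} and asymptotics for weak noise \cite{JSS} or rare transitions \cite{PQ}.

The most accurate methods use transfer operators on spaces of holomorphic functions. They apply equally to Lyapunov exponents of random matrix products, whose calculation was singled out as a problem by Kingman \cite{Kingman}. For strictly positive matrices, Pollicott's determinant method \cite{Pollicott,PollicottHMM,JM} has a cost that is subexponential in $b$. Collocation of the transfer operator converges exponentially in the degree \cite{BS}, which leads to a cost polynomial in $b$ for a \emph{fixed} contracting instance. These estimates depend on a contraction rate. The rate can be exponentially close to one in terms of $L$, and there may be no contraction once zero entries are allowed. For Lyapunov exponents in unbounded dimension, hardness results are given in \cite{TB}.

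In this paper, we compute $h$ within $2^{-b}$ in time $L^{O(1)}(b+\log d)^{O(d)}$ for every stationary hidden Markov process, with absolute implied constants (Theorem~\ref{thm:main}). The linear growth of the exponent in $d$ is optimal under the exponential time hypothesis, and the problem is NP-hard if $d$ is unrestricted (Theorem~\ref{thm:hard}). For Lyapunov exponents of positive matrices, we obtain a cost that is polylogarithmic in the ratio of the entries (Theorem~\ref{thm:lyap}). These are results on complexity. We give no closed formula for $h$ and have not optimized the constants.

The guiding idea comes from the work of Danczul, Hofreither, and Sch\"oberl \cite{DHS} on fractional diffusion, which builds on \cite{MR}. They approximate a whole parametric family of Stieltjes and complete Bernstein functions with one set of poles. The error for each member is reduced to that of the Cauchy kernel, and thus to the size of
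\begin{align}
\label{eq:r}
r_\Xi(z):=\prod_{j=1}^k\frac{z-\xi_j}{z+\xi_j},\qquad \Xi=\{\xi_1,\dots,\xi_k\}\subset(0,\infty),
\end{align}
on an interval. In our setting, the contribution of one letter to \eqref{eq:entropy} depends on the past and the future only through two nonnegative vectors. We treat these vectors as parameters and approximate uniformly in them. Their distribution, which is Blackwell's measure in the case of the past, is then never needed.

Three further ingredients have precedents. Holomorphic continuation of products of positive matrices goes back to Ruelle \cite{Ruelle}. Pruning a measure by Carath\'eodory's theorem after each step of an evolution is the recombination method of Litterer and Lyons \cite{LL}. Alternating between squaring and reducing an alphabet is how Tal and Vardy construct polar codes \cite{TV}. Their degrading step merges letters, for which the worst-case error decays only like a power of the alphabet size \cite{KT}. We reweight letters and obtain stretched exponential decay.

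The paper is organized as follows. Section~\ref{sec:profiles} reduces entropy rates and Lyapunov exponents to a function of two vectors, which we call the profile. In Section~\ref{sec:rational}, we show that profiles are nearly determined by their values on a small grid. Section~\ref{sec:algorithms} contains the algorithms and the main results, and Section~\ref{sec:hard} the lower bound. Two routine proofs are deferred to Appendix~\ref{sec:appendix}.

\section{Functions of Stieltjes type in hidden Markov models}
\label{sec:profiles}
For a vector or matrix, $|\cdot|$ denotes the sum of the absolute values of its entries. A \emph{model} is a finite family $\cM=(M_y)$ of nonnegative $d\times d$ matrices whose sum $P$, the \emph{transition matrix}, is row-stochastic. Zero matrices are ignored in all sums. The initial distribution $\pi$ is fixed, and $H_n(\cM)$ is defined by \eqref{eq:entropy} even if $\pi$ is not stationary for $\cM$. We write $\cM^2:=(M_yM_{y'})_{y,y'\in\cY}$. The following standard facts are proved in Appendix~\ref{sec:appendix}.

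\begin{lemma}
\label{lemma:basic}
Let $\cM$ be a model and $n\in\N$.
\begin{itemize}
\item[1.] There holds $H_{2n}(\cM)=H_n(\cM^2)$.
\item[2.] If $\pi^TP=\pi^T$, then $0\le H_n(\cM)/n-h\le(\ln d)/n$.
\item[3.] If $\cM'$ is a model on the same alphabet $\cY$ with $\sum_y|M_y-M_y'|\le\eta\le1/(2n)$, then
\[
|H_n(\cM)-H_n(\cM')|\le n^2\eta\ln(\#\cY)+\sqrt{n\eta}.
\]
\end{itemize}
\end{lemma}

By the first two claims, about $b$ squarings determine $h$ to $b$ digits. The obstacle is that each of them also squares the size of the alphabet.

\subsection{Ensembles and their profiles}
\begin{definition}
An ensemble is a finitely supported probability measure $\mu$ on the nonnegative $d\times d$ matrices $A$ with $|A|=1$. Its mean is $\sum_A\mu(A)A$. With a model $\cM$ we associate the ensemble and the vector
\[
\mu_\cM:=\frac1d\sum_y|M_y|\,\delta_{M_y/|M_y|},\qquad \beta_\cM:=-\sum_y\ln(|M_y|)\,M_y\one\in\R^d.
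\]
\end{definition}
The mean of $\mu_\cM$ is $P/d$. Conversely, an ensemble $\nu$ with mean $P/d$ equals $\mu_\cN$ for the model
\begin{align}
\label{eq:model}
\cN=\big(d\,\nu(A)A\big)_{A\in\operatorname{supp}\nu},
\end{align}
whose transition matrix is again $P$. For a finitely supported probability measure $\mu$ on positive matrices, the Lyapunov exponent is
\[
\gamma(\mu):=\lim_{n\to\infty}\frac1n\,\mathbb E\ln|A_1\cdots A_n|,
\]
where the $A_i$ are independent with law $\mu$. We treat two cases in parallel.
\begin{itemize}
\item[(E)] For entropy rates, $\varphi:=\varphi_E$ and $c_\varphi:=1$. All ensembles are admitted.
\item[(L)] For Lyapunov exponents, $\varphi:=\ln$ and $c_\varphi:=1/\vartheta$ with $0<\vartheta\le1/4$. We admit the ensembles whose atoms have all entries at least $\vartheta$.
\end{itemize}
In both cases, $\varphi$ is a compensated superposition of the kernels considered in \cite{DHS},
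\[
\ln t=\int_0^\infty\Big(\frac1{\zeta+1}-\frac1{\zeta+t}\Big)d\zeta,\qquad t\ln t=\int_0^\infty\Big(\frac t{\zeta+1}-\frac t{\zeta+t}\Big)d\zeta,
\]
and is holomorphic in $\C\setminus(-\infty,0]$.

\begin{definition}
The profile of an admitted ensemble $\mu$ is the function
\[
f_\mu(a,x):=\sum_A\mu(A)\,\varphi\big(t_A(a,x)\big),\qquad t_A(a,x):=\frac{a^TAx}{(\one^Ta)(\one^Tx)},
\]
of two nonzero nonnegative vectors $a,x\in\R^d$. The supremum norm over all such pairs is denoted by $\norm{\cdot}$.
\end{definition}

\subsection{Replacement of ensembles}
Ensembles with close profiles can be exchanged for each other. As in Lindeberg's method, we exchange one factor at a time, so that no mixing rate enters.

\begin{lemma}
\label{lemma:replace}
$\,$
\begin{itemize}
\item[1.] In case (E), let $\cM$ and $\cN$ be models with the same transition matrix $P$. Then
\[
\Big|H_n(\cM)-H_n(\cN)-\pi^T\sum_{i=0}^{n-1}P^i(\beta_\cM-\beta_\cN)\Big|\le nd^2\norm{f_{\mu_\cM}-f_{\mu_\cN}}.
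\]
\item[2.] In case (L), there holds $|\gamma(\mu)-\gamma(\nu)|\le\norm{f_\mu-f_\nu}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $H^{(i)}$ be the entropy of a word whose first $i$ letters are generated by $\cM$ and whose remaining $n-i$ letters are generated by $\cN=(N_y)$. For a prefix $u$ of $i-1$ letters of $\cM$ and a suffix $v$ of $n-i$ letters of $\cN$, put $a_u^T:=\pi^TM_u$ and $x_v:=N_v\one$, where $M_u$ and $N_v$ are the corresponding products. Then
\[
H^{(i)}=-\sum_{u,v}\sum_y\varphi_E(a_u^TM_yx_v),\qquad H^{(i-1)}=-\sum_{u,v}\sum_y\varphi_E(a_u^TN_yx_v).
\]
Terms with $a_u=0$ or $x_v=0$ vanish. For nonzero $a$ and $x$, the rule $\varphi_E(st)=s\varphi_E(t)+st\ln s$ with $s=|a||x||M_y|$ gives
\[
\sum_y\varphi_E(a^TM_yx)=d|a||x|f_{\mu_\cM}(a,x)+a^TPx\,\ln(|a||x|)+a^T\Big(\sum_y\ln(|M_y|)M_y\Big)x.
\]
The same identity holds for $\cN$, with the same middle term. Since $\sum_ua_u^T=\pi^TP^{i-1}$ and $\sum_vx_v=\one$, we obtain
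\[
H^{(i)}-H^{(i-1)}-\pi^TP^{i-1}(\beta_\cM-\beta_\cN)=-d\sum_{u,v}|a_u||x_v|\,(f_{\mu_\cM}-f_{\mu_\cN})(a_u,x_v).
\]
Here $\sum_u|a_u|=1$ and $\sum_v|x_v|=d$. Summation over $i=1,\dots,n$ proves the first claim.

For the second claim, condition on all factors of $|A_1\cdots A_n|=\one^TA_1\cdots A_n\one$ except $A_i$. The product takes the form $a^TA_ix$. The conditional expectation of its logarithm is $f_\mu(a,x)+\ln(|a||x|)$ if $A_i$ has law $\mu$. Changing this law to $\nu$ therefore costs at most $\norm{f_\mu-f_\nu}$. We do so for each $i$ and divide by $n$.
\end{proof}

\section{Rational interpolation of profiles}
\label{sec:rational}
In view of Lemma~\ref{lemma:replace}, we look for an ensemble with few atoms whose profile is close to a given one. We show that it suffices to match the two profiles on a fixed grid.

\subsection{Zolotar\"ev's minimal deviation problem}
Throughout, $\Xi$ consists of $k$ distinct positive nodes, $r_\Xi$ is defined by \eqref{eq:r}, and $\norm{\cdot}_\Sigma$ is the maximum norm on an interval $\Sigma$. We have $|r_\Xi|\le1$ in $\C_+:=\{\operatorname{Re}z>0\}$ and $|r_\Xi|=1$ on $i\R$. The following result is classical; see \cite{BT} for the explicit bound.

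\begin{theorem}[Zolotar\"ev]
\label{thm:zolotarev}
Let $\Sigma=[\alpha,1]$ with $0<\alpha<1$. For every $k\in\N$ there is a set $\mathcal Z\subset\Sigma$ of $k$ distinct nodes, given by elliptic functions, such that
\[
\norm{r_{\mathcal Z}}_\Sigma\le2\exp\Big(-\frac{\pi^2k}{2\ln(4/\alpha)}\Big).
\]
\end{theorem}

\subsection{Simultaneous approximation of products of Cauchy kernels}
Let $\Xi_j:=\Xi\setminus\{\xi_j\}$. The interpolation error of the Cauchy kernel, on which the analysis in \cite{DHS} rests, can be written for $\lambda>0$ as
\begin{align}
\label{eq:kernel}
\frac1{z+\lambda}-\sum_{j=1}^k\frac{c_j(\lambda)}{z+\xi_j}=\frac{r_\Xi(\lambda)r_\Xi(z)}{z+\lambda},\qquad c_j(\lambda):=\frac{2\xi_j}{\lambda+\xi_j}\,\frac{r_{\Xi_j}(\lambda)}{r_{\Xi_j}(\xi_j)}.
\end{align}
This is trivial for $\lambda\in\Xi$. Otherwise it follows by comparing residues and using $r_\Xi(\lambda)r_\Xi(-\lambda)=1$. On the imaginary axis, the error in \eqref{eq:kernel} is orthogonal to the interpolant. This well-known property lets us pass to several variables without multiplying $r_\Xi$ by a Lebesgue constant.

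\begin{lemma}
\label{lemma:schwarz}
Let $F$ be holomorphic in $\C_+^m$ with $|F|\le B$, and let $\Lambda_\Xi:=\sum_j|r_{\Xi_j}(\xi_j)|^{-1}$. Then, for all $\lambda\in(0,\infty)^m$,
\[
|F(\lambda)|\le B\Big(\sum_{i=1}^mr_\Xi(\lambda_i)^2\Big)^{1/2}+\Lambda_\Xi^m\max_{\Xi^m}|F|.
\]
\end{lemma}
\begin{proof}
The Hardy space $H^2(\C_+)$ has the reproducing kernel $(z+\bar w)^{-1}$. Its $m$-fold tensor product is $H^2(\C_+^m)$, on which multiplication by $F$ has norm at most $B$. Put
\[
e_i(z):=\frac{\sqrt{2\lambda_i}}{z+\lambda_i},\qquad u_i(z):=\sqrt{2\lambda_i}\sum_{j=1}^k\frac{c_j(\lambda_i)}{z+\xi_j}.
\]
Then $e_i$ is a unit vector, and $e_i-u_i=r_\Xi(\lambda_i)\,r_\Xi e_i$ by \eqref{eq:kernel}. This difference has norm $|r_\Xi(\lambda_i)|$. It vanishes on $\Xi$ and is therefore orthogonal to $u_i$. Hence $\langle e_i,u_i\rangle=\langle u_i,u_i\rangle=1-r_\Xi(\lambda_i)^2$. For $e:=e_1\otimes\dots\otimes e_m$ and $u:=u_1\otimes\dots\otimes u_m$ we infer
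\[
\norm{e-u}_{H^2}^2=1-\prod_{i=1}^m\big(1-r_\Xi(\lambda_i)^2\big)\le\sum_{i=1}^mr_\Xi(\lambda_i)^2.
\]
By the reproducing property, $F(\lambda)=\langle Fe,e\rangle=\langle Fe,e-u\rangle+\langle Fe,u\rangle$. The first term is at most $B\norm{e-u}_{H^2}$ in modulus. The second one equals
\[
\sum_{j_1,\dots,j_m}F(\xi_{j_1},\dots,\xi_{j_m})\prod_{i=1}^m\frac{4\lambda_i\xi_{j_i}}{(\lambda_i+\xi_{j_i})^2}\,\frac{r_{\Xi_{j_i}}(\lambda_i)}{r_{\Xi_{j_i}}(\xi_{j_i})},
\]
whose modulus is at most $\Lambda_\Xi^m\max_{\Xi^m}|F|$.
\end{proof}

\subsection{Approximability of profiles}
To apply Lemma~\ref{lemma:schwarz}, we need bounds that hold for all admitted ensembles at once.

\begin{lemma}
\label{lemma:holomorphic}
Let $A$ be an atom of an admitted ensemble.
\begin{itemize}
\item[1.] With the principal roots $a_i=z_i^{1/3}$ and $x_i=z_{d+i}^{1/3}$, the function $z\mapsto\varphi(t_A(a,x))$ is holomorphic in $\C_+^{2d}$ and bounded by $4c_\varphi$.
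\item[2.] Any two values $t,t'$ of $t_A$ at nonnegative vectors satisfy $|\varphi(t)-\varphi(t')|\le c_\varphi|t-t'|^{1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
All $a_i$ and $x_j$ have argument less than $\pi/6$ in modulus. Hence the numerator and the denominator of $t_A$ are nonzero, with arguments less than $\pi/3$ in modulus. Moreover,
\[
\tfrac12\min_{i,j}A_{ij}\,|a||x|\le|a^TAx|\le|a||x|,\qquad\tfrac34|a||x|\le|(\one^Ta)(\one^Tx)|\le|a||x|.
\]
Thus $t=t_A(a,x)$ is nonzero, $|\arg t|<2\pi/3$, and $\frac12\min A_{ij}\le|t|\le\frac43$. This gives $|t\ln t|\le4$ in case (E), and $|\ln t|\le\ln(2/\vartheta)+2\pi/3\le4/\vartheta$ in case (L).

At nonnegative vectors, $t_A$ takes values in $[\min A_{ij},1]$. The second claim follows in case (E) from the Cauchy--Schwarz inequality and $\int_0^1(1+\ln t)^2dt=1$. In case (L) it follows from $|\varphi'|\le1/\vartheta$ and $|t-t'|\le1$.
\end{proof}

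\begin{theorem}
\label{thm:certificate}
Let $0<\sigma\le1/d$, $\Sigma=[\sigma^3,1]$, and $\cT:=\{\xi^{1/3}:\xi\in\Xi\}$. Any two admitted ensembles satisfy
\[
\norm{f_\mu-f_\nu}\le c_\varphi\sqrt{2d}\,\big(2\sqrt\sigma+8\norm{r_\Xi}_\Sigma\big)+\Lambda_\Xi^{2d}\max_{\cT^d\times\cT^d}|f_\mu-f_\nu|.
\]
\end{theorem}
\begin{proof}
By homogeneity, we may assume that $a$ and $x$ are probability vectors. Then $a':=(1-d\sigma)a+\sigma\one$ and $x':=(1-d\sigma)x+\sigma\one$ are probability vectors with entries in $[\sigma,1]$, and
\[
|t_A(a,x)-t_A(a',x')|\le\max_{i,j}|a_ix_j-a_i'x_j'|\le2d\sigma.
\]
By the second part of Lemma~\ref{lemma:holomorphic}, passing to $(a',x')$ changes each of the two profiles by at most $c_\varphi\sqrt{2d\sigma}$. The cubes of the entries of $a'$ and $x'$ lie in $\Sigma$. By the first part, Lemma~\ref{lemma:schwarz} applies to $f_\mu-f_\nu$ as a function of $z$, with $m=2d$ and $B=8c_\varphi$.
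\end{proof}

\begin{corollary}
\label{cor:sparse}
There is an absolute constant $C$ with the following property. For every admitted ensemble $\mu$ and $0<\delta<1/2$, there is an ensemble $\nu$ with the same mean and $\norm{f_\mu-f_\nu}\le\delta$ that is supported on at most $d^2+\big(C\ln^2(dc_\varphi/\delta)\big)^{2d}$ atoms of $\mu$.
\end{corollary}
\begin{proof}
Take $\sigma=\delta^2/(32dc_\varphi^2)$ and $\Xi=\mathcal Z$. By Theorem~\ref{thm:zolotarev}, $k=O(\ln^2(dc_\varphi/\delta))$ nodes make the first term in Theorem~\ref{thm:certificate} at most $\delta$. Matching the mean and the grid values imposes $d^2+k^{2d}$ linear equations on nonnegative weights, and $\mu$ solves them. By Carath\'eodory's theorem for cones, some solution has at most that many nonzero weights. They sum to one because the means agree and $|A|=1$ for all atoms.
\end{proof}

\section{The framework of repeated squaring}
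\label{sec:algorithms}
We now turn Corollary~\ref{cor:sparse} into an algorithm and apply it after every squaring. All running times count bit operations, and $\log$ denotes the binary logarithm.

\subsection{Node selection and reduction}
Rational nodes simplify the bit complexity, and the following ones achieve Zolotar\"ev's rate up to a constant in the exponent. For an integer $\ell\ge\max\{4,\log d\}$, let
\[
\cT_\ell:=\Big\{2^{-i}\Big(1+\frac j{2\ell}\Big):1\le i\le\ell,\ 0\le j<2\ell\Big\},\qquad\Xi:=\{\tau^3:\tau\in\cT_\ell\},\qquad\sigma:=2^{-\ell},
\]
so that $k=2\ell^2$. Every $\lambda\in\Sigma=[\sigma^3,1]$ is within a factor $8$ of at least $2\ell$ nodes, each of which contributes a factor at most $7/9$ to $|r_\Xi(\lambda)|$. Distinct nodes differ by a factor at least $1+1/(4\ell)$, whence $|\xi-\xi'|/(\xi+\xi')\ge1/(9\ell)$. Therefore
\begin{align}
\label{eq:nodes}
\norm{r_\Xi}_\Sigma\le(7/9)^{2\ell}\le2^{-\ell/2},\qquad\Lambda_\Xi\le\Lambda_\ell:=k(9\ell)^k.
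\end{align}
We put $D:=d^2+(2\ell^2)^{2d}$.

\begin{algorithm}[Reduction]
\label{algo:reduce}
Input: An admitted ensemble $\mu$ with rational data, and $\ell$.
\begin{itemize}
\item[1.] For every atom $A$ and all $a,x\in\cT_\ell^d$, compute a dyadic approximation of $\varphi(t_A(a,x))$ with error at most $\Lambda_\ell^{-2d}2^{-\ell/2}$. Collect these numbers and the entries of $A$ in a vector $V_A\in\mathbb Q^D$.
\item[2.] Compute a vertex $\nu$ of the polytope
\[
\Big\{\nu\in[0,\infty)^{\operatorname{supp}\mu}:\sum_A\nu(A)V_A=\sum_A\mu(A)V_A\Big\}.
\]
\end{itemize}
Output: The ensemble $\nu$.
\end{algorithm}

\begin{lemma}
\label{lemma:reduce}
Algorithm~\ref{algo:reduce} runs in time polynomial in $D$ and the bit length of $\mu$. Its output has at most $D$ atoms and the same mean as $\mu$, and it satisfies
\[
\norm{f_\mu-f_\nu}\le11\,d\,c_\varphi2^{-\ell/2}.
\]
\end{lemma}
\begin{proof}
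Step~1 evaluates logarithms of positive rational numbers to $O(d\ell^3)$ digits, which takes polynomial time. The polytope contains $\mu$ and consists of ensembles with the mean of $\mu$. A vertex has at most $D$ nonzero coordinates and can be found in polynomial time by linear programming \cite{Schrijver}. On the grid, the two profiles differ by at most $2\Lambda_\ell^{-2d}2^{-\ell/2}$. Theorem~\ref{thm:certificate} and \eqref{eq:nodes} bound the error by $(10c_\varphi\sqrt{2d}+2)2^{-\ell/2}$, and the claim follows from $d\ge2$.
\end{proof}

\subsection{Entropy rates}
To keep the bit lengths bounded, we round after each reduction. Rounding may destroy the stationarity of $\pi$, which is why Lemma~\ref{lemma:replace} was stated for block entropies.

\begin{algorithm}[Entropy rate]
\label{algo:entropy}
Input: A rational model $\cM_0$, a rational stationary distribution $\pi$, and $b\in\N$.
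\begin{itemize}
\item[1.] Set $\ell=2b+6\lceil\log d\rceil+8$ and $p=2\ell+\lceil\log(2d^2D^2)\rceil$.
\item[2.] For $j=0,\dots,\ell-1$ do
\begin{itemize}
\item[2.1] apply Algorithm~\ref{algo:reduce} in case (E) to the ensemble of $\cM_j^2$, and let $\cN_j$ be the model \eqref{eq:model} of the output,
\item[2.2] with $n_j=2^{\ell-j-1}$ and the transition matrix $Q_j$ of $\cM_j^2$, compute within absolute error $1$ the number
\[
g_j:=\pi^T\sum_{i=0}^{n_j-1}Q_j^i\big(\beta_{\cM_j^2}-\beta_{\cN_j}\big),
\]
\item[2.3] round all entries of $\cN_j$ down to multiples of $2^{-p}$, and restore the row sums of the transition matrix by increasing the diagonal of the first matrix. Call the result $\cM_{j+1}$.
\end{itemize}
\item[3.] Compute $H_1(\cM_\ell)$ within absolute error $1$.
\end{itemize}
Output: The computed value $\tilde h$ of $2^{-\ell}\big(H_1(\cM_\ell)+\sum_jg_j\big)$.
\end{algorithm}

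We can now prove the main result.

\begin{theorem}
\label{thm:main}
For every stationary hidden Markov process with $d\ge2$ states and rational data of bit length $L$, Algorithm~\ref{algo:entropy} returns $\tilde h$ with $|h-\tilde h|\le2^{-b}$. Its running time is at most $L^{C}(b+\log d)^{Cd}$ with an absolute constant $C$.
\end{theorem}
\begin{proof}
The models $\cM_j^2$ and $\cN_j$ have the same transition matrix. The first part of Lemma~\ref{lemma:basic}, Lemma~\ref{lemma:replace}, and Lemma~\ref{lemma:reduce} yield
\[
|H_{2n_j}(\cM_j)-g_j-H_{n_j}(\cN_j)|\le11\,n_jd^32^{-\ell/2}.
\]
Step~2.3 changes the model by at most $2d^2D2^{-p}\le4^{-\ell}/D$ in total. Since $n_j\le2^\ell$, the third part of Lemma~\ref{lemma:basic} gives
\[
|H_{n_j}(\cN_j)-H_{n_j}(\cM_{j+1})|\le n_j2^{-\ell}+2^{-\ell/2}\le n_jd^32^{-\ell/2}.
\]
These estimates telescope, and $\sum_jn_j<2^\ell$. Hence
\[
\Big|H_{2^\ell}(\cM_0)-H_1(\cM_\ell)-\sum_jg_j\Big|\le12\cdot2^\ell d^32^{-\ell/2}.
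\]
We apply the second part of Lemma~\ref{lemma:basic} to $\cM_0$ and add the $\ell+1$ evaluation errors to find
\[
|h-\tilde h|\le12\,d^32^{-\ell/2}+2^{-\ell}(\ln d+\ell+1)\le13\,d^32^{-\ell/2}\le2^{-b}.
\]

For $j\ge1$, the model $\cM_j$ has at most $D$ letters, and its entries are multiples of $2^{-p}$ in $[0,1]$. By Lemma~\ref{lemma:reduce}, steps~2.1 and 2.3 thus take time polynomial in $L$ and $D$ in every round. The same holds for step~3 and for evaluating the vectors $\beta$, whose entries are polynomially bounded, to polynomially many digits.

The geometric sum in step~2.2 is the upper right block of
\[
\begin{pmatrix}Q_j&I\\0&I\end{pmatrix}^{n_j},
\]
which we form by fewer than $\ell$ squarings in fixed-point arithmetic. All exact powers involved have row-sum norm at most $2^\ell$. A squaring therefore amplifies an error of norm at most one by a factor at most $2^{\ell+2}$, and polynomially many digits suffice. The bound on the running time follows from $\ell\le D\le(b+\log d)^{O(d)}$.
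\end{proof}

\begin{remark}
Suppose that the input $U$ and the output $Y$ of a finite-state channel jointly form a stationary hidden Markov process. The information rate $h(U)+h(Y)-h(U,Y)$ is then obtained from three calls of Algorithm~\ref{algo:entropy}. Likewise, the capacity of an ergodic Gilbert--Elliott channel is $\ln2$ minus the entropy rate of a two-state noise process \cite{MB}. It can thus be computed in time polynomial in $b$ and the bit length of the channel parameters.
\end{remark}

\subsection{Lyapunov exponents}
In case (L), the ratio of the matrix entries takes the role of a condition number, and it enters only through its logarithm.

\begin{theorem}
\label{thm:lyap}
Let $\mu$ be a finitely supported probability measure on positive $d\times d$ matrices with rational data of bit length $L$. Let $\kappa$ be the largest ratio of two entries of the same matrix. Then $\gamma(\mu)$ can be computed within $2^{-b}$ in time $L^C(b+\log(d\kappa))^{Cd}$ with an absolute constant $C$. For fixed $d$, this is polynomial in $L$ and $b$.
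\end{theorem}
\begin{proof}
Dividing each matrix $A$ by $|A|$ changes $\gamma$ by $\mathbb E\ln|A|$ and produces an ensemble $\mu_0$. Let $\mathcal C_\kappa$ be the set of positive matrices in which any two entries of a common row or column have ratio at most $\kappa$. This set is closed under products and positive scaling. If $A\in\mathcal C_{2\kappa}$ and $|A|=1$, then all entries of $A$ are at least $\vartheta:=(2d\kappa)^{-2}$.

Given $\mu_j$, let $A,A'$ be independent with this law. Let $\mu_j'$ be the law of $AA'/|AA'|$, and put $g_j:=\mathbb E\ln|AA'|$. Grouping the factors in pairs shows that
\[
\gamma(\mu_j)=\tfrac12g_j+\tfrac12\gamma(\mu_j').
\]
We obtain $\mu_{j+1}$ by applying Algorithm~\ref{algo:reduce} to $\mu_j'$ and rounding the atoms and the weights, keeping their sums equal to one. Let $\eta:=2^{-\ell}$. With $O(\ell+\log(D/\vartheta))$ digits, each matrix entry changes by a factor in $[e^{-\eta},e^\eta]$, and the weights change by at most $\eta$ in total. By induction, the atoms of $\mu_j$ and $\mu_j'$ lie in $\mathcal C_{\kappa e^{2j\eta}}\subset\mathcal C_{2\kappa}$ for $j\le\ell$. All ensembles are therefore admitted in case (L).

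Rounding changes the profile by at most $\eta+\eta\ln(1/\vartheta)\le\eta/\vartheta$. Lemmas~\ref{lemma:replace} and \ref{lemma:reduce} then give $|\gamma(\mu_j')-\gamma(\mu_{j+1})|\le12\,d\vartheta^{-1}2^{-\ell/2}$. Furthermore, $|\gamma(\mu_\ell)|\le\ln(1/\vartheta)$, because $\vartheta|B|\le|BA|\le|B|$ for every atom $A$ and every nonnegative matrix $B$. Altogether,
\[
\Big|\gamma(\mu_0)-\sum_{j=0}^{\ell-1}2^{-j-1}g_j\Big|\le13\,d\vartheta^{-1}2^{-\ell/2}.
\]
Some $\ell=O(b+\log(d\kappa))$ makes this at most $2^{-b-1}$, and we evaluate each $g_j$ within $2^{-b-1}$. As before, every round takes time polynomial in $L$ and $D$.
\end{proof}

\section{Optimality of the exponent}
\label{sec:hard}
It remains to ask whether the degree of the polynomial in Theorem~\ref{thm:main} must grow with $d$. We use the following result of \cite{CHKX}. Unless the exponential time hypothesis fails, no algorithm decides whether a graph on $N$ vertices has a clique of size $q$ in time $G(q)N^{o(q)}$, for any computable function $G$.

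Our reduction encodes cliques in Taylor coefficients of the entropy rate. They are recovered with the next lemma, which is proved in Appendix~\ref{sec:appendix}.

\begin{lemma}
\label{lemma:coefficients}
Let $R,J,s\in\N$, and let $\Psi$ be holomorphic near the closed polydisc of radius $1/R$ about $0\in\C^3$, with $|\Psi|\le1$ on it. Then all Taylor coefficients of $\Psi$ of order at most $J$ can be computed within $2^{-s}$ from approximate values of $\Psi$ at $(J+1)^3$ rational points of $(0,1/R)^3$. The bit length of the points, the number of digits required, and the running time are polynomial in $J$, $s$, and $\log R$.
\end{lemma}

\begin{theorem}
\label{thm:hard}
If $d$ is part of the input and $b$ is given in unary, approximating $h$ within $2^{-b}$ is NP-hard under polynomial-time Turing reductions. Unless the exponential time hypothesis fails, it cannot be done in time $G(d)(L+b)^{o(d)}$ for any computable $G$.
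\end{theorem}
\begin{proof}
Consider a simple graph on $\{1,\dots,N\}$ and $2\le q\le N$. We decide whether it has a $q$-clique in time $N^{O(1)}$, using $N^{O(1)}$ entropy rates with $d=q+2$ and $L+b\le N^{O(1)}$. Both claims follow from this.

\emph{Step 1: cliques and power sums.}
Put $m:=qN$ and $K:=\binom q2$. Let $W$ be the adjacency matrix, extended by zero to $\{0,\dots,m\}^2$, and let $\mathcal B:=\{j/(m+1):1\le j\le m+1\}$. Inverting a Vandermonde matrix, we find in polynomial time rational numbers $c_{\lambda\lambda'}$ with
\[
W(\alpha,\alpha')=\sum_{\lambda,\lambda'\in\mathcal B}c_{\lambda\lambda'}\,\lambda^{\alpha}(\lambda')^{\alpha'},\qquad0\le\alpha,\alpha'\le m.
\]
We introduce a letter $y=(i,j,\lambda,\lambda')$ whenever $1\le i<j\le q$ and $c_y:=c_{\lambda\lambda'}\ne0$. The vector $v_y$, indexed by $0,\dots,q+1$, has $v_y(i)=\lambda$, $v_y(j)=\lambda'$, and all other entries equal to one. For $\alpha=(\alpha_1,\dots,\alpha_{q+1})\in\N_0^{q+1}$ with $|\alpha|=m$, there holds
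\[
S(\alpha):=\sum_yc_y\prod_{i=1}^{q+1}v_y(i)^{\alpha_i}=\sum_{1\le i<j\le q}W(\alpha_i,\alpha_j)\in\{0,\dots,K\}.
\]
The value $K$ is attained if and only if the graph has a $q$-clique. Here $\alpha_{q+1}$ serves as a slack variable.

For a word $u=y_1\dots y_n$, possibly empty, let $c_u$ and $v_u(i)$ be the products over its letters, and put $z_u:=\sum_{i=1}^{q+1}v_u(i)\in(0,q+1]$. The multinomial theorem gives
\[
Z_n:=\sum_{u\text{ of length }n}c_uz_u^m=\sum_{|\alpha|=m}\binom m\alpha S(\alpha)^n\in\mathbb Z.
\]
The sum $\sum_\alpha\binom m\alpha\prod_{j=0}^{K-1}(S(\alpha)-j)$ is an explicit integer combination of $Z_0,\dots,Z_K$. It is nonzero exactly if there is a $q$-clique. It thus suffices to compute these integers.

\emph{Step 2: a generating function.}
For $\theta=(\theta_0,\theta_1,\theta_2)$, let $w_y:=\theta_1\max\{c_y,0\}+\theta_2\max\{-c_y,0\}$, and extend $w$ multiplicatively to words. Define
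\[
\Psi(\theta):=\sum_uw_u\,\varphi_E(1+\theta_0z_u),\qquad R:=\Big\lceil4\Big(q+1+\sum_y|c_y|\Big)\Big\rceil,
\]
where $u$ runs over all finite words. The series is holomorphic for $|\theta_i|<2/R$. For $|\theta_i|\le1/R$ we have $|\theta_0z_u|\le1/4$ and $\sum_y|w_y|\le1/4$, so that $|\Psi|\le\frac43\cdot\frac54\ln\frac43\le1$.

The coefficient of $\zeta^m$ in $\varphi_E(1+\zeta)$ is $(-1)^m/(m(m-1))$, and $w_y=\theta_1c_y$ if $\theta_2=-\theta_1$. In terms of the Taylor coefficients of $\Psi$, this means that
\[
Z_n=(-1)^mm(m-1)\sum_{n_1+n_2=n}(-1)^{n_2}\Psi_{m,n_1,n_2}.
\]
We use Lemma~\ref{lemma:coefficients} with $J=m+K$ and $2^s>2m^2(K+1)$, and note that $\log R\le N^{O(1)}$. It remains to evaluate $\Psi$ to $N^{O(1)}$ digits at rational points $\theta\in(0,1/R)^3$ of bit length $N^{O(1)}$.

\emph{Step 3: a process with $q+2$ states.}
Fix such a point. Let $\rho$ be the probability vector on $\{0,\dots,q+1\}$ proportional to $(1,\theta_0,\dots,\theta_0)$, and let $s_i:=\sum_yw_yv_y(i)\le1/4$. We add terminal letters $*$ and $\dagger_0,\dots,\dagger_{q+1}$. With the unit vectors $\mathbf e_i$, we set
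\[
M_y:=w_y\operatorname{diag}(v_y),\qquad M_*:=\tfrac12\one\rho^T,\qquad M_{\dagger_i}:=(\tfrac12-s_i)\,\mathbf e_i\rho^T.
\]
This is a rational model with a positive transition matrix. Its stationary distribution is $\pi_i=\rho_i/(\bar n(1-s_i))$, where $\bar n:=\sum_i\rho_i/(1-s_i)\le4/3$.

After each terminal letter, the state is drawn afresh from $\rho$. The output therefore splits into independent, identically distributed phrases of mean length $\bar n$. By Abramov's formula \cite{Abramov}, the entropy of one phrase is $\bar nh$. With $p_i(u):=w_uv_u(i)$, the phrases $u\,*$ and $u\,\dagger_i$ have the probabilities
\[
\tfrac12\sum_i\rho_ip_i(u)=\tfrac12\rho_0w_u(1+\theta_0z_u)\qquad\text{and}\qquad(\tfrac12-s_i)\rho_ip_i(u),
\]
respectively. Consequently,
\[
-\bar nh=\frac{\rho_0}2\Psi(\theta)+\sum_i\rho_i\sum_up_i(u)\Big[\tfrac12\ln\frac{\rho_0w_u}2+(\tfrac12-s_i)\ln\big((\tfrac12-s_i)\rho_ip_i(u)\big)\Big].
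\]
The double sum can be evaluated in polynomial time. Indeed, for any positive multiplicative function $\chi$ on words,
\[
\sum_up_i(u)=\frac1{1-s_i},\qquad\sum_up_i(u)\ln\chi(u)=\frac1{(1-s_i)^2}\sum_yp_i(y)\ln\chi(y).
\]
Since $\rho_0\ge4/5$, an approximation of $h$ within $2^{-b}$ yields $\Psi(\theta)$ within $2^{2-b}$. This completes the reduction.
\end{proof}

\begin{remark}
The processes in this proof regenerate with probability at least $3/4$ in each step. The lower bound thus persists for rapidly forgetting filters, while Theorem~\ref{thm:main} needs no forgetting at all. The reduction uses large alphabets, and we do not know the optimal exponent for binary output.
\end{remark}

\appendix
\section{Appendix}
\label{sec:appendix}

\begin{proof}[Proof of Lemma \ref{lemma:basic}]
The first claim holds by definition. For the second, subadditivity gives $h\le H_n/n$. Split a word of length $jn$ into $j$ blocks, and condition each block on the earlier ones and on the hidden state at its beginning. With the hidden chain $(X_i)$ and the output $(Y_i)$, the Markov property and stationarity yield
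\[
H_{jn}\ge j\,H(Y_1,\dots,Y_n\mid X_0)\ge j(H_n-\ln d).
\]
We divide by $jn$ and let $j\to\infty$.

For the third claim, replace $\cM$ by $\cM'$ at one position at a time. In the notation of the proof of Lemma~\ref{lemma:replace}, each replacement changes the law of the word in the $\ell_1$-norm by
\[
\sum_{u,y,v}|a_u^T(M_y-M_y')x_v|\le\sum_y|M_y-M_y'|\le\eta,
\]
because the entries of $\sum_ua_u$ and $\sum_vx_v$ are at most one. The two laws thus have $\ell_1$-distance $\delta\le n\eta\le1/2$. By \cite[Theorem 17.3.3]{CT}, their entropies differ by at most $\delta\ln((\#\cY)^n/\delta)$. The claim follows from $\delta\ln(1/\delta)\le\sqrt\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:coefficients}]
Put $\varepsilon:=2^{-s-2}(J+3)^{-2}R^{-J-1}$. For a multi-index $\mathbf n=(n_0,n_1,n_2)$ of order at most $J$, let $\Delta_{\mathbf n}$ be the tensor-product divided difference of $\Psi$ with nodes $\varepsilon,2\varepsilon,\dots,(n_i+1)\varepsilon$ in the variable $\theta_i$. Integration over the torus $|\theta_i|=1/R$ gives
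\[
\Delta_{\mathbf n}=\frac1{(2\pi\mathrm i)^3}\oint\frac{\Psi(\theta)}{\prod_i\theta_i^{n_i+1}}\prod_{i=0}^2\prod_{j=1}^{n_i+1}\Big(1-\frac{j\varepsilon}{\theta_i}\Big)^{-1}d\theta.
\]
Without the double product, this is Cauchy's formula for $\Psi_{\mathbf n}$. The double product has at most $J+3$ factors, and $|j\varepsilon/\theta_i|\le(J+1)R\varepsilon$. It therefore differs from one by at most $2(J+3)^2R\varepsilon$. Hence
\[
|\Delta_{\mathbf n}-\Psi_{\mathbf n}|\le2(J+3)^2R^{J+1}\varepsilon=2^{-s-1}.
\]
Finally, $\Delta_{\mathbf n}$ is a rational linear combination of values of $\Psi$ whose coefficients have absolute sum at most $(2/\varepsilon)^J$. It suffices to know these values within $2^{-s-1}(\varepsilon/2)^J$.
\end{proof}

\end{document}
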